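# Elementary generation of SL₂(ℤ[t, t⁻¹])

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that every $2\times2$ matrix of determinant one over $\mathbb Z[t,t^{-1}]$ is a product of elementary matrices, and deduce that four matrices generate $\mathrm{SL}_2(\mathbb Z[t,t^{-1}])$. This settles the one-variable case over $\mathbb Z$ left open by Bachmuth and Mochizuki in 1982, together with the question of finite generation. The proof is a height reduction, loosely analogous to Allcock's treatment of Lorentzian lattices. Its geometric input is that unit squares centered at the points of a plane lattice of covolume one must overlap, unless they tile the plane. We obtain the same conclusion with $\mathbb Z$ replaced by any subring of $\mathbb Q$.

## 1. Introduction

This paper concerns $2\times 2$ matrices over $R=\mathbb Z[t,t^{-1}]$, the integral group ring of the infinite cyclic group. For a commutative ring $S$, let $E_n(S)$ be the subgroup of $\mathrm{SL}_n(S)$ generated by elementary matrices. Suslin [14] proved that $\mathrm{SL}_n(R)=E_n(R)$ for $n\ge3$. For $n=2$ the rings closest to $R$ behave badly. Cohn [7] found that
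$$\begin{pmatrix}1+2t&4\\-t^2&1-2t\end{pmatrix}$$
does not lie in $E_2(\mathbb Z[t])$, and Grunewald, Mennicke and Vaserstein [8] showed that $\mathrm{SL}_2(\mathbb Z[t])$ has free quotients of arbitrarily large rank. Bachmuth and Mochizuki [3] proved that $\mathrm{SL}_2\ne E_2$ for Laurent polynomials over $\mathbb Z$ in two or more variables. They left the case of one variable open.

The group $\mathrm{SL}_2(R)$ is known not to be finitely presented; see Krstić and McCool [11], Bux and Wortman [4], and Knudson [10]. As far as we know, it has remained undecided whether it equals $E_2(R)$, and even whether it is finitely generated. Abramenko [1] discusses both questions and proves negative results for other rings.

We answer both questions affirmatively. Theorem 7.3 states that $\mathrm{GL}_2(R)$ is generated by $\mathrm{GL}_2(\mathbb Z)$ and $\operatorname{diag}(1,t)$, and that $\mathrm{SL}_2(R)$ is generated by
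$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\t^{-1}&1\end{pmatrix}.$$

We take the general idea of reducing a height from Allcock [2], who studied the automorphism groups of Lorentzian lattices $\Lambda\oplus II_{1,1}$ without constructing fundamental domains. He assigns a height to each null vector, and lowers it using a covering of Euclidean space by balls. The points that are only just covered need a separate argument. The stabilizer of a null vector is handled by means of translations.

Our problem has the same shape. The Hermitian $2\times2$ matrices over $R$, with $\bar t=t^{-1}$, form a lattice $\Lambda\oplus II_{1,1}$ over $\mathbb Z[t+t^{-1}]$ with $\Lambda=R$. Elementary matrices act on it as translations. If $t$ is specialized to a fourth or sixth root of unity, the covering argument becomes Euclid's algorithm. The ring $R$ has no division algorithm, however, so we need a different height and a different covering.

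We attach the height to a *frame*, which is a rational plane spanned by a basis of $\mathbb Q[t,t^{-1}]^2$. The frames form a connected graph, and the theorem amounts to the connectedness of the subgraph of frames of height one. Each frame carries two lattices of covolume one. Passing to a neighboring frame multiplies the height by the area spanned by a vector of one lattice and a vector of the other. The covering statement, Lemma 3.1, supplies enough areas less than $1$ to route a path around a frame of large height. As in [2], the constant is exactly critical. Much of the work goes into the case of equality, which we treat by moving among the frames that contain a fixed line. In these respects the argument resembles [2], but it uses none of its theorems.

Some other ingredients are familiar. Rerouting a path around its highest vertices is Whitehead's peak reduction. Our graph sits in the product of two trees used in [4]. Frames may be viewed as vector bundles on $\mathbb P^1_{\mathbb Z}$ that become trivial over $\mathbb Q$, and the edges as elementary modifications. The use of small lattice vectors to drive an induction recalls Tate's computation of $K_2(\mathbb Q)$ [13, §11].

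Section 2 introduces frames and heights, and Section 3 collects three classical facts. Section 4 defines the graph and computes how the height changes along an edge. Section 5 studies the frames containing a given line. Section 6 defines a second measure of complexity by reduction modulo a prime. The main theorem is proved in Section 7, and Section 8 treats some related rings.

## 2. Frames

Put $R_{\mathbb Q}=\mathbb Q[t,t^{-1}]$, $M=R^2$ and $M_{\mathbb Q}=R_{\mathbb Q}^2$. A *frame* is a two-dimensional $\mathbb Q$-subspace $U$ of $M_{\mathbb Q}$ spanned by an $R_{\mathbb Q}$-basis of $M_{\mathbb Q}$. Given a frame, every vector has a unique finite expansion $\sum t^ku_k$ with $u_k\in U$. We call $u_0$ its *constant term*. Set
$$U^+=\bigoplus_{k\ge0}t^kU,\qquad U^-=\bigoplus_{k\le0}t^kU,\qquad M^\pm=M\cap U^\pm ,$$
so that $U=U^+\cap U^-$. The *height* of $U$ is the index
$$\operatorname{ht}U=[\,M:tM^+\oplus M^-\,].$$

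The determinants of pairs of vectors of $U$ lie in $\mathbb Q\,t^{k}$ for a unique integer $k$, which we call $\deg U$. Either of $U^\pm$ determines $\deg U$. We measure areas and covolumes in $U$ by
$$[u,u']=\bigl|\,t^{-\deg U}\det(u,u')\,\bigr| .$$
Let $\Lambda=M\cap U$, and let $\Lambda^\pm\subset U$ be the group of constant terms of elements of $M^\pm$. Thus
$$\Lambda^+\cong M^+/tM^+,\qquad \Lambda^-\cong M^-/t^{-1}M^-,\qquad \Lambda\subset\Lambda^+\cap\Lambda^- .$$

Replacing $U$ by $tU$ transports all these objects by multiplication by $t$, and does not change the height. The substitution $t\mapsto t^{-1}$, which we call the *flip*, permutes the frames and exchanges the superscripts $+$ and $-$. It preserves heights, because $[M:M^+\oplus t^{-1}M^-]=[M:tM^+\oplus M^-]$. So each statement below has a flipped version, which we use freely.

**Lemma 2.1.** *Let $U$ be a frame.*

*(i) The height of $U$ is finite.*

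*(ii) $\Lambda^+$ and $\Lambda^-$ are lattices of covolume $1$ in $U$, and $\Lambda$ has finite index in each.*

*(iii) The following are equivalent: $\operatorname{ht}U=1$; $\Lambda$ has covolume $1$; $U$ is spanned by an $R$-basis of $M$.*

*Proof:* For large $j$ we have
$$t^j\,\mathbb Z[t]^2\subset M^+\subset t^{-j}\,\mathbb Z[t]^2,$$
and similarly for $M^-$.

(i) These inclusions show that $M/(tM^+\oplus M^-)$ is a finitely generated abelian group. It is torsion because $M_{\mathbb Q}=tU^+\oplus U^-$.

(ii) The $\mathbb Z[t]$-module $M^+$ is finitely generated, so $\Lambda^+$ is a finitely generated group. It contains $\Lambda$, which spans $U$. Hence both are lattices.

Lift a basis of $\Lambda^+$ to $m_1,m_2\in M^+$. The lowest coefficient $\kappa$ of $\det(m_1,m_2)$ is an integer, and $|\kappa|$ is the covolume of $\Lambda^+$. For every $i\geq1$ we have
$$M^+=\mathbb Z[t]m_1+\mathbb Z[t]m_2+t^iM^+ .$$
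Express $(t^j,0)$ and $(0,t^j)$ in this way and take their determinant. This gives
$$t^{2j}\equiv g\cdot\det(m_1,m_2)\pmod{t^{\,i+\deg U}\,\mathbb Z[t]}$$
for some $g\in\mathbb Z[t]$. For large $i$, comparison of lowest coefficients shows that $\kappa$ divides $1$. The flip gives the assertion for $\Lambda^-$.

(iii) Suppose $\operatorname{ht}U=1$. Any $m\in M^+$ is then a sum $a+b$ with $a\in tM^+$ and $b\in M^-$. The vector $b=m-a$ lies in $M^+\cap M^-=\Lambda$ and is the constant term of $m$. So $\Lambda=\Lambda^+$ has covolume $1$.

If $\Lambda$ has covolume $1$, a basis of $\Lambda$ has determinant $\pm t^{\deg U}$ and so is an $R$-basis of $M$. Finally, if $U$ is spanned by an $R$-basis then $M=\bigoplus t^k\Lambda$, and the height is $1$. ∎

By a *line* of $U$ we mean a one-dimensional $\mathbb Q$-subspace $\ell$. Let $s_\ell$ generate $M\cap\ell$. Choose generators $v_\ell^\pm$ of $\Lambda^\pm\cap\ell$ so that
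$$s_\ell=c^+v_\ell^+=c^-v_\ell^-$$
with positive integers $c^\pm=c^\pm(U,\ell)$. A positive integer $c$ divides $c^+$ exactly when
$$s_\ell/c\in M+tU^+ .\tag{2.1}$$
In particular $c^+$ depends only on $\ell$ and $U^+$. Likewise $c^-$ depends only on $\ell$ and $U^-$.

## 3. Reference: three classical facts

Nothing in this section is new. The first lemma plays the part that bounds on covering radii play in [2]. Unit squares centered at the points of a lattice of covolume $1$ have density $1$. If they do not overlap, they tile the plane. The lemma says that in this case two of them share a whole side.

**Lemma 3.1.** *Suppose a lattice of covolume $1$ in $\mathbb R^2$ has no nonzero point $(x,y)$ with $|x|<1$ and $|y|<1$. Then it contains $(1,0)$ or $(0,1)$ as a primitive vector.*

*Proof:* Minkowski's linear forms theorem [5, Appendix B] provides a nonzero lattice point with $|x|\le1$ and $|y|<1$. By hypothesis we may take it to be $(1,y)$. In the same way there is a lattice point $(x,1)$ with $|x|<1$. Their determinant $1-xy$ is an integer strictly between $0$ and $2$, so $xy=0$. Thus $(1,0)$ or $(0,1)$ lies in the lattice, and the hypothesis forces it to be primitive. ∎

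The *Farey graph* of a rank two lattice has the rational lines as its vertices. Two lines are adjacent when their primitive vectors form a basis.

**Lemma 3.2.** *The Farey graph remains connected after the removal of any set of pairwise nonadjacent vertices.*

*Proof:* The graph is connected by Euclid's algorithm. If $v,w$ is a basis, the neighbors of $\mathbb Qv$ are the lines $\mathbb Q(w+kv)$ with $k\in\mathbb Z$. Consecutive ones are adjacent. If $\mathbb Qv$ is removed then none of these neighbors is, so a path through $\mathbb Qv$ can be diverted along them. ∎

The last fact is the Birkhoff–Grothendieck theorem in rank two. See [9] for a proof over an arbitrary field.

**Theorem 3.3.** *Let $F$ be a field and $P=F[t,t^{-1}]^2$. Let $P^+$ be a finitely generated $F[t]$-submodule of $P$, and $P^-$ a finitely generated $F[t^{-1}]$-submodule. Suppose each generates $P$ over $F[t,t^{-1}]$. Then there are an $F[t]$-basis $e_1,e_2$ of $P^+$ and integers $a\ge b$ such that $t^ae_1,\,t^be_2$ is an $F[t^{-1}]$-basis of $P^-$.*

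## 4. The graph of frames

If $\ell$ and $\ell'$ are distinct lines of a frame $U$, then
$$U'=\ell\oplus t\ell'$$
is another frame. Let $X$ be the graph whose vertices are the frames, with $U$ and $tU$ identified, and whose edges are all such pairs $U,U'$. The relation is symmetric, since the same construction applied to the lines $t\ell',\ell$ of $U'$ returns $tU$.

We mark objects belonging to $U'$ with a prime. From the definitions,
$$U'^+=\ell+tU^+,\qquad U'^-=U^-+t\ell' ,\tag{4.1}$$
and therefore
$$\begin{aligned}M'^+&=\{m\in M^+:\text{the constant term of $m$ lies in }\ell\},\\ M'^-&=t\cdot\{m\in M^-:\text{the constant term of $m$ lies in }\ell'\}.\end{aligned}\tag{4.2}$$

**Lemma 4.1.** *The graph $X$ is connected.*

*Proof:* Every frame has the form $g\,\mathbb Q^2$ with $g\in\mathrm{GL}_2(R_{\mathbb Q})$. Multiplying $g$ on the right by an element of $\mathrm{GL}_2(\mathbb Q)$ does not change the frame. Multiplying it by $\operatorname{diag}(1,t)^{\pm1}$ crosses an edge. These elements generate every invertible diagonal matrix, and every elementary matrix with a monomial entry. Since $R_{\mathbb Q}$ is Euclidean, they generate $\mathrm{GL}_2(R_{\mathbb Q})$. ∎

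For distinct lines $\ell,\ell'$ of $U$, define
$$\delta(\ell,\ell')=[\,v_\ell^+,\,v_{\ell'}^-\,]=\frac{[\,s_\ell,s_{\ell'}\,]}{c^+(U,\ell)\,c^-(U,\ell')}.\tag{4.3}$$

**Lemma 4.2.** *Let $U'=\ell\oplus t\ell'$ and $\delta=\delta(\ell,\ell')$. Then*

*(i) $\operatorname{ht}U'=\delta\cdot\operatorname{ht}U$;*

*(ii) $c^-(U',\ell)=\delta\,c^+(U,\ell)$ and $c^+(U',t\ell')=\delta\,c^-(U,\ell')$;*

*(iii) $c^+(U',\ell)$ divides $c^+(U,\ell)$.*

*Proof:* Write $v=v_\ell^+$ and $w=v_{\ell'}^-$, and extend $v$ to a basis $v,u$ of $\Lambda^+$.

(i) Choose $m_1\in M^+$ with constant term $u$, and $m_2\in M^-$ with constant term $w$. Put $C=tM'^+\oplus M^-$. By (4.2),
$$tM^+\oplus M^-=C+\mathbb Z\,tm_1,\qquad tM'^+\oplus M'^-=C+\mathbb Z\,tm_2 .$$
Let $\varphi:M\to U/\ell$ send $\sum t^ku_k$ to the class of $u_1$. Its kernel is $M\cap\mathbb QC$. The group $M/C$ is finitely generated by Lemma 2.1(i). Hence $\ker\varphi/C$ is finite and $\varphi(M)$ is infinite cyclic. Whenever $\varphi(m)\neq0$ we have
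$$[M:C+\mathbb Zm]=|\ker\varphi/C|\cdot[\varphi(M):\mathbb Z\varphi(m)].$$
The ratio of the two heights is therefore $|\varphi(tm_2)/\varphi(tm_1)|=[v,w]/[v,u]=\delta$.

(ii) The elements of $M'^-$ whose constant term relative to $U'$ lies in $\ell$ form the group $M\cap(\ell+t^{-1}U'^-)$. By (4.1) this is $M^-$. For such an element, the new constant term is the projection of the old one to $\ell$ along $\ell'$.

So $\Lambda'^-\cap\ell$ is the projection of $\Lambda^-$ to $\ell$ along $\ell'$. As $\Lambda^-$ has covolume $1$, this projection is generated by $s_\ell/[s_\ell,w]$. Thus
$$c^-(U',\ell)=[s_\ell,w]=\delta\,c^+(U,\ell).$$
The other formula is the flipped version of this one.

(iii) This follows from (2.1), because $U'^+\subset U^+$. ∎

## 5. Cusps

A *cusp* is a line of some frame, considered up to multiplication by powers of $t$. A vertex of $X$ *lies on* the cusp $\ell$ if one of the frames representing it contains $\ell$. Both ends of the edge from $U$ to $\ell\oplus t\ell'$ lie on the cusps $\ell$ and $\ell'$. Cusps are our counterparts of the null vectors of [2].

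Throughout this section $\ell$ is fixed and all frames contain it. We write $s=s_\ell$ and $c^\pm(U)=c^\pm(U,\ell)$.

A *forward step* replaces $U=\ell\oplus\ell'$ by $\ell\oplus t\ell'$, and a *backward step* replaces it by $\ell\oplus t^{-1}\ell'$. The reverse of a forward step is a backward step. For a forward step from $U$ to $U'$, Lemma 4.2 gives
$$\frac{\operatorname{ht}U'}{\operatorname{ht}U}=\frac{c^-(U')}{c^+(U)},\qquad c^+(U')\mid c^+(U).\tag{5.1}$$
Choose $\ell'$ so that $v_\ell^-,v_{\ell'}^-$ is a basis of $\Lambda^-$. Then $\delta(\ell,\ell')=c^-(U)/c^+(U)$, so $c^-(U')=c^-(U)$. We call such a forward step *economical*. The flip gives the corresponding statements and terminology for backward steps.

Call $\ell+tU^+$ the *parent* of $U^+$, and $\ell+t^{-1}U^-$ the parent of $U^-$. Taking parents $j\ge0$ times gives the $j$th *ancestor*. By (4.1), every forward step replaces $U^+$ by its parent, and every backward step replaces $U^-$ by its parent. We need two more observations, each with its flipped version.

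*Any two modules $U^+$ and $W^+$ have a common ancestor.* Write $U=\ell\oplus\mathbb Qu$ and $W=\ell\oplus\mathbb Qw$. After rescaling, $w=t^ku+fs$ with $f\in R_{\mathbb Q}$. The $j$th ancestor of $W^+$ is $\mathbb Q[t]s+\mathbb Q[t]t^jw$. For large $j$ this equals $\mathbb Q[t]s+\mathbb Q[t]t^{j+k}u$, which is an ancestor of $U^+$.

*If $U^+$ is the parent of $W^+$, then some backward step from $U$ replaces $U^+$ by $W^+$.* With $w$ as above, $s$ and $tw$ form a basis of $U^+$. So the constant term of $tw$ relative to $U$ spans a line $\ell'\ne\ell$. Then $W^+=U^++t^{-1}\ell'$, and the backward step using $\ell'$ does what is wanted.

**Lemma 5.1.** *All sufficiently distant ancestors of $U^+$ have $c^+=1$.*

*Proof:* Since $s$ belongs to a basis of $M_{\mathbb Q}$, the ideal generated by its two entries contains a positive integer $q$. Also $s\notin pM$ for each prime $p$, so $s$ is nonzero over the field $\mathbb F_p((t))$. The maximal ideals of $\mathbb Z((t))$ containing $q$ are the ideals $(p)$ with $p\mid q$. Hence the entries of $s$ generate the unit ideal of $\mathbb Z((t))$.

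Choose a linear form $\lambda$ over $\mathbb Z((t))$ with $\lambda(s)=1$, and extend it to $M_{\mathbb Q}$. Write $U=\ell\oplus\mathbb Qu$, and let $c$ be the value of $c^+$ for the $j$th ancestor. By (2.1), some $m\in M$ has the form
$$m=fs+t^{j+1}g\,u,\qquad f,g\in\mathbb Q[t],\quad f(0)=1/c .$$
If $j$ is so large that $t^j\lambda(u)\in\mathbb Q[[t]]$, the constant coefficient of $\lambda(m)$ is $1/c$. But $\lambda(m)$ has integer coefficients, so $c=1$. ∎

We say that $U$ is *low* (on $\ell$) if $c^+(U)=c^-(U)=1$.

**Lemma 5.2.**

*(i) From a frame that is not low, some sequence of steps leads to a low frame of strictly smaller height, without ever increasing the height.*

*(ii) Any two low frames are joined by a sequence of steps through low frames. All low frames have the same height.*

*Proof:* (i) If $c^+>c^-$, an economical forward step lowers the height, by (5.1). If $c^+<c^-$, an economical backward step does.

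Suppose $c^+=c^-=c>1$, and take economical forward steps. They preserve $c^-=c$, and they preserve the height as long as they start from a frame with $c^+=c$. By Lemma 5.1 and (5.1) we eventually reach a frame with $c^+<c$. From there the height can be lowered.

Thus the height can be lowered from any frame that is not low. Since heights are positive integers, repetition ends at a low frame.

(ii) Let $U$ and $W$ be low. By (5.1) and its flipped version, all ancestors of a module with $c^\pm=1$ also have $c^\pm=1$. We travel from $U$ to $W$ in four stages.

1. Take economical forward steps until the plus part of the current frame is an ancestor of $W^+$.
2. Take backward steps that bring the plus part down to $W^+$.
3. Take economical backward steps until the minus part is an ancestor of $W^-$. Say this takes $j$ steps. The current frame has degree $\deg W-j$, so its minus part is the $j$th ancestor of $W^-$.
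4. Take $j$ forward steps that bring the minus part down to $W^-$. They return the plus part to $W^+$.

We arrive at $W^+\cap W^-=W$. Every frame on the way is low, so (5.1) shows that the height never changes. ∎

We define the *height of the cusp* $\ell$ to be the common height of its low frames. Let $X_{<H}$ and $X_{\le H}$ be the full subgraphs of $X$ on the vertices of height $<H$ and $\le H$. The following restatement is what we will use.

**Corollary 5.3.** *If $c^+(U)\,c^-(U)>1$, the cusp $\ell$ has height less than $\operatorname{ht}U$. For any $H$, the vertices of $X_{<H}$ lying on $\ell$ belong to a single component of $X_{<H}$.* ∎

## 6. Reduction modulo a prime

Some edges leave the height unchanged. To make progress along them we need a second invariant.

Fix a prime $p$ and a frame $U$. Let $P=M/pM$, and let $P^\pm$ be the image of $M^\pm$ in $P$. Since $M^\pm\cap pM=pM^\pm$, we have
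$$P^\pm=M^\pm/pM^\pm,\qquad P^+/tP^+=\Lambda^+/p\Lambda^+,\qquad P^-/t^{-1}P^-=\Lambda^-/p\Lambda^- .$$
Choose $e_1,e_2$ and $a\geq b$ as in Theorem 3.3.

Let $T=M/(tM^+\oplus M^-)$, a group of order $\operatorname{ht}U$. The natural map $tP^+\oplus P^-\to P$ has kernel isomorphic to the $p$-torsion subgroup of $T$, and cokernel $T/pT$. These have the same dimension. In terms of the basis $e_1,e_2$, the two dimensions are
$$\max(a,0)+\max(b,0)\qquad\text{and}\qquad\max(-a,0)+\max(-b,0).$$
Hence $b=-a$ and $a=\dim T/pT$. We call this number the *defect* $d(U)$. It is positive exactly when $p$ divides $\operatorname{ht}U$.

Let $L$ be a rank one direct summand of the $\mathbb F_p[t,t^{-1}]$-module $P$. There are a vector $e$ and an integer $n$ such that
$$L\cap P^+=\mathbb F_p[t]\,e,\qquad L\cap P^-=\mathbb F_p[t^{-1}]\,t^ne .$$
We call $n$ the *degree* of $L$ with respect to $U$. Put $d=d(U)$. The summand $L_0$ spanned by $e_1$ has degree $d$. For any other summand, $e=f_1e_1+f_2e_2$ with $f_2$ a nonzero polynomial. The condition $t^ne\in P^-$ then forces $n\le-d$. It follows that
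$$\text{a summand of degree }n\ge0\text{ can exist only if }n=d(U).\tag{6.1}$$

Now suppose $p\mid\operatorname{ht}U$. Then $L_0$ is the only summand of positive degree, and
$$P^+\cap P^-\subset L_0 .$$
We call a line $\ell$ of $U$ *$+$special* if $v_\ell^+$ and $e_1$ span the same subspace of $\Lambda^+/p\Lambda^+$, and *$+$generic* otherwise. Similarly, $\ell$ is *$-$special* if $v_\ell^-$ and $t^de_1$ span the same subspace of $\Lambda^-/p\Lambda^-$, and *$-$generic* otherwise. Of two lines adjacent in the Farey graph of $\Lambda^\pm$, at most one is $\pm$special.

**Lemma 6.1.** *Suppose $p\mid\operatorname{ht}U$.*

*(i) If $\ell$ is $\pm$generic, then $p$ divides $c^\pm(U,\ell)$.*

*(ii) If $\ell$ is $+$generic and $\ell'\ne\ell$ is $-$generic, then $U'=\ell\oplus t\ell'$ has defect $d(U)-1$.*

*(iii) If $\ell$ is $+$special and $\ell'\ne\ell$ is $-$generic, then $U'$ has defect $d(U)$, and $t\ell'$ is $+$generic in $U'$.*

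*Proof:* (i) The image of $s_\ell$ in $P$ lies in $P^+\cap P^-$, hence in $L_0\cap P^+=\mathbb F_p[t]e_1$. If $p\nmid c^+$, its image in $\Lambda^+/p\Lambda^+$ is a nonzero multiple of that of $v_\ell^+$. So $\ell$ is $+$special. The other sign is treated in the same way.

(ii) By (4.2), $P'^+$ is the preimage in $P^+$ of the subspace spanned by $v_\ell^+$ modulo $p$. Likewise $P'^-$ is $t$ times the preimage in $P^-$ of the subspace spanned by $v_{\ell'}^-$ modulo $p$.

As $\ell'$ is $-$generic, $L_0\cap P'^-$ is generated by $t\cdot t^{d-1}e_1=t^de_1$. As $\ell$ is $+$generic, $L_0\cap P'^+$ is generated by $te_1$. So $L_0$ has degree $d-1\ge0$ with respect to $U'$, and (6.1) applies.

(iii) This time $L_0\cap P'^+$ is generated by $e_1$. So $L_0$ still has degree $d$, and it is the distinguished summand for $U'$ as well.

Any element of $M'^+$ whose constant term lies in $t\ell'$ belongs to
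$$M\cap(t\ell'+tU'^+)=tM^+ .$$
If $t\ell'$ were $+$special in $U'$, we would therefore have $e_1\in tP^++tP'^+=tP^+$. This is false. ∎

## 7. The generation theorem

We now show that a path in $X$ between frames of height one can be pushed down to height one. Fix an integer $H\ge2$ and a prime $p$ dividing $H$. Defects and generic lines will refer to this prime.

We refer to the components of $X_{<H}$ as *colors*. By Corollary 5.3, a cusp of height $<H$ has a well-defined color, shared by all the vertices of $X_{<H}$ lying on it.

Let $U$ have height $H$. A line $\ell$ of $U$ is *active* if $c^+c^->1$. Its cusp then has height $<H$, so we may speak of the color of $\ell$. Generic lines of either sign are active by Lemma 6.1(i), so active lines exist.

A line is *neutral* if $c^+=c^-$, that is, if $v_\ell^+=v_\ell^-$. Every line that is not neutral is active. Neutral lines are the source of the critical case in Lemma 3.1, much as deep holes are the source of the critical case in [2].

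**Lemma 7.1.** *All active lines of a frame of height $H$ have the same color.*

*Proof:* We use induction on the defect $d\ge1$. So assume the lemma for frames of height $H$ and defect less than $d$, and let $U$ have height $H$ and defect $d$. We first record three facts.

(a) *If $\delta(\ell,\ell')<1$, the cusps $\ell$ and $\ell'$ have height $<H$ and the same color.* Indeed, $\ell\oplus t\ell'$ has height $<H$ and lies on both.

(b) *If $\delta(\ell,\ell')=1$, with $\ell$ $+$generic and $\ell'$ $-$generic, then $\ell$ and $\ell'$ have the same color.* The frame $U'=\ell\oplus t\ell'$ has height $H$, and it has defect $d-1$ by Lemma 6.1(ii). By Lemmas 4.2(ii) and 6.1(i), both $\ell$ and $t\ell'$ are active in $U'$. So the inductive hypothesis applies. (When $d=1$ this situation cannot arise, since frames of height $H$ have positive defect.)

(c) *If $\ell$ is neutral, there is a $-$generic line $\ell'$ with $\delta(\ell,\ell')=1$. If moreover $\Lambda^+\ne\Lambda^-$, then $\ell'$ is not neutral.* The vector $v=v_\ell^+$ is primitive in $\Lambda^-$, so it extends to a basis $v,w$ of $\Lambda^-$. At most one of $w$ and $w+v$ spans a $-$special line. Take $\ell'$ to be a $-$generic one of these two lines. If $\ell'$ were neutral, $\Lambda^+$ would contain a basis of $\Lambda^-$. The two lattices would then coincide, having equal covolumes.

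Call a line *typical* if it is $+$generic, or $-$generic, or not neutral. Typical lines are active.

*Step 1: all typical lines of $U$ have the same color.*

Suppose first that $\Lambda^+\ne\Lambda^-$. No two neutral lines are adjacent in the Farey graph of $\Lambda^+$, for otherwise $\Lambda^-$ would contain a basis of $\Lambda^+$. By Lemma 3.2, the lines that are not neutral form a connected subgraph.

Let $\ell_1,\ell_2$ be adjacent lines of this subgraph. Use the basis $v_1=v^+_{\ell_1}$, $v_2=v^+_{\ell_2}$ of $\Lambda^+$ as coordinates, and apply Lemma 3.1 to $\Lambda^-$. Neither $v_1$ nor $v_2$ is a primitive vector of $\Lambda^-$, since neither line is neutral. So there is a primitive vector $w\in\Lambda^-$ with
$$[v_1,w]<1,\qquad[v_2,w]<1 .$$
Put $\ell'=\mathbb Qw$. For each $i$, either $\ell'=\ell_i$ or $\delta(\ell_i,\ell')<1$. By (a), $\ell_1$ and $\ell_2$ have the same color. Hence all lines that are not neutral share one color.

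A neutral $+$generic line has this color too, by (c) and (b). The flipped argument handles a neutral $-$generic line.

Now suppose $\Lambda^+=\Lambda^-$. Every line is neutral, and $\delta=1$ for lines adjacent in the Farey graph. By Lemma 3.2 the $+$generic lines form a connected subgraph. Of two adjacent $+$generic lines at least one is $-$generic, so they have the same color by (b). Finally, every $-$generic line has a $+$generic neighbor, and (b) applies again.

This completes Step 1, for every frame $U$ of height $H$ and defect $d$. Write $\chi(U)$ for the color of its typical lines.

*Step 2: every active line $\ell$ of $U$ has color $\chi(U)$.*

We may assume that $\ell$ is not typical. Then $\ell$ is $+$special, and
$$c^+(U,\ell)=c^-(U,\ell)=c>1 .$$
By Lemma 5.1, there is a least $r\ge1$ such that the $r$th ancestor of $U^+$, taken with respect to $\ell$, has $c^+<c$. We argue by induction on $r$, treating all frames of height $H$ and defect $d$ at once.

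Choose $\ell'$ as in (c), and put $U'=\ell\oplus t\ell'$. This frame has height $H$. By Lemma 6.1(iii) it has defect $d$, and $t\ell'$ is $+$generic in it. Thus $\ell'$ is typical in $U$ and $t\ell'$ is typical in $U'$. They define the same cusp, so
$$\chi(U)=\chi(U').$$

By Lemma 4.2(ii) we have $c^-(U',\ell)=c$, so $\ell$ is active in $U'$. If it is typical in $U'$, its color is $\chi(U')$ and we are done. If not, it is neutral, so $c^+(U',\ell)=c$. Since $U'^+$ is the parent of $U^+$, we then have $r\geq2$, and the number attached to $U'$ and $\ell$ is $r-1$. By induction, $\ell$ has color $\chi(U')$. ∎

**Theorem 7.2.** *For every $H\ge1$, the graph $X_{\le H}$ is connected.*

*Proof:* Let $H\ge2$. Extend the coloring from $X_{<H}$ to $X_{\le H}$ by giving each vertex of height $H$ the color of its active lines. We claim that adjacent vertices of $X_{\le H}$ have the same color.

We need only consider an edge from a frame $U$ of height $H$ to a frame $U'=\ell\oplus t\ell'$ with $\delta=\delta(\ell,\ell')\le1$. By Lemma 2.1, the covolume of $\Lambda$ is an integer greater than $1$. So $[s_\ell,s_{\ell'}]\ge2$. By (4.3), either $c^+(U,\ell)>1$ or $c^-(U,\ell')>1$.

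Suppose the former, so that $U$ has the color of $\ell$. If $\delta<1$, then $U'$ is a vertex of $X_{<H}$ lying on the cusp $\ell$, and so has this color. If $\delta=1$, then $\ell$ is active in $U'$ by Lemma 4.2(ii), and again $U'$ has this color. In the other case the same argument applies to $\ell'$. This proves the claim.

It follows that distinct components of $X_{\le H-1}$ lie in distinct components of $X_{\le H}$, for every $H\ge2$. Each path in $X$ has bounded height, so distinct components of any $X_{\le H}$ lie in distinct components of $X$. But $X$ is connected, by Lemma 4.1. ∎

Write
$$x(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad y(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix},\qquad \tau=\begin{pmatrix}1&0\\0&t\end{pmatrix}.$$

**Theorem 7.3.** *Let $R=\mathbb Z[t,t^{-1}]$.*

*(i) $\mathrm{GL}_2(R)$ is generated by $\mathrm{GL}_2(\mathbb Z)$ and $\tau$.*

*(ii) $\mathrm{SL}_2(R)=E_2(R)$.*

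*(iii) $\mathrm{SL}_2(R)$ is generated by $x(1)$, $y(1)$, $x(t)$ and $y(t^{-1})$.*

*Proof:* (i) Let $G$ be the group generated by $\mathrm{GL}_2(\mathbb Z)$ and $\tau$. It contains the scalar matrix $t$. By Lemma 2.1(iii), the frames of height one are the $g\,\mathbb Q^2$ with $g\in\mathrm{GL}_2(R)$. Such a frame determines $g$ up to right multiplication by $\mathrm{GL}_2(\mathbb Z)$. So each vertex of $X_{\le1}$ determines a coset $gG$.

Suppose $U=g\,\mathbb Q^2$ and $U'=\ell\oplus t\ell'$ both have height one. In $U$ we have $\Lambda^\pm=\Lambda=g\,\mathbb Z^2$. The equation $\delta(\ell,\ell')=1$ says that $s_\ell,s_{\ell'}$ is a basis of this lattice. These vectors are therefore the columns of $g\gamma$ for some $\gamma\in\mathrm{GL}_2(\mathbb Z)$, and $U'=g\gamma\tau\,\mathbb Q^2$.

Adjacent vertices of $X_{\le1}$ thus determine the same coset. By Theorem 7.2 there is only one coset, so $G=\mathrm{GL}_2(R)$.

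(ii) The matrices $\operatorname{diag}(1,\pm t^k)$ normalize $E_2(R)$. Together with $E_2(R)$ they generate a group containing $\mathrm{GL}_2(\mathbb Z)$ and $\tau$. By (i), every element of $\mathrm{GL}_2(R)$ is an element of $E_2(R)$ times one of these diagonal matrices. If the determinant is $1$, the diagonal factor is trivial.

(iii) For a unit $u$ put $w(u)=x(u)\,y(-u^{-1})\,x(u)$. The four given matrices generate $w(1)$ and $w(t)$, and hence
$$w(t)\,w(1)^{-1}=\operatorname{diag}(t,t^{-1}).$$
Conjugating $x(1)$ and $x(t)$ by powers of this matrix gives $x(t^k)$ for all $k$. These generate all the $x(a)$, and conjugation by $w(1)$ gives all the $y(a)$. Now apply (ii). ∎

## 8. Other rings, and comparison with earlier results

Following Cohn [7], call $S$ a $GE_2$-ring if $\mathrm{GL}_2(S)$ is generated by elementary and diagonal matrices. For commutative $S$ this is equivalent to $\mathrm{SL}_2(S)=E_2(S)$. The following standard argument transfers Theorem 7.3 to certain localizations.

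**Lemma 8.1.** *Let $S$ be an integral domain and a $GE_2$-ring. Let $\pi$ be a prime element such that $S/\pi S$ is Euclidean. Then $S[\pi^{-1}]$ is a $GE_2$-ring.*

*Proof:* Let $g\in\mathrm{GL}_2(S[\pi^{-1}])$. After multiplying by a scalar, we may suppose that its entries lie in $S$. Its determinant is then $\pi^k$ times a unit of $S$. If $k=0$ we are done.

Otherwise $g$ is singular modulo $\pi$. Euclid's algorithm provides elementary row operations over $S/\pi S$ that make one row vanish. Lift these operations to $S$, and then divide that row by $\pi$. This lowers $k$, and we finish by induction. ∎

**Corollary 8.2.** *Let $A$ be a subring of $\mathbb Q$, and let $S$ be $A[t,t^{-1}]$ or $A[t,t^{-1},(1-t)^{-1}]$. Then $\mathrm{SL}_2(S)=E_2(S)$. If $A=\mathbb Z[1/N]$, this group is finitely generated.*

*Proof:* Invert the prime divisors $p$ of $N$ one at a time. At each stage the quotient in Lemma 8.1 is $\mathbb F_p[t,t^{-1}]$. This treats $\mathbb Z[1/N][t,t^{-1}]$, and the case of a general $A$ follows by taking unions. Next invert $1-t$, for which the quotient is the Euclidean ring $A$.

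If $A=\mathbb Z[1/N]$, then $S$ is additively generated by a finitely generated group $V$ of units. As in Theorem 7.3(iii), $E_2(S)$ is generated by $w(1)$, the matrices $\operatorname{diag}(u,u^{-1})$ for $u$ in a generating set of $V$, and the matrices $x(u)$ for $u$ in a set of representatives of $V/V^2$. ∎

Theorem 7.3 and Suslin's theorem [14] together give $\mathrm{SL}_n(R)=E_n(R)$ for every $n$. So the integral group ring of the infinite cyclic group is generalized Euclidean in Cohn's sense, although $\mathbb Z[t]$ is not [7], and neither is the group ring of $\mathbb Z^2$ [3]. The theorem also completes the description of the finiteness properties of $\mathrm{SL}_2(R)$. This group is finitely generated, and by [4] it is not of type $FP_2$.

*Remark:* Lemmas 3.1 and 3.2 are special to the integers. We make no claim about Laurent polynomials in two variables over a field, a case that also lies outside the theorem of [3]. See [6] and [12] for background on elementary generation over graded and polynomial rings.

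## References

[1] P. Abramenko. On finite and elementary generation of $\mathrm{SL}_2(R)$. Preprint, arXiv:0808.1095, 2008.

[2] D. Allcock. New complex- and quaternion-hyperbolic reflection groups. *Duke Math. J.*, 103:303–333, 2000.

[3] S. Bachmuth and H. Y. Mochizuki. $E_2\ne SL_2$ for most Laurent polynomial rings. *Amer. J. Math.*, 104:1181–1189, 1982.

[4] K.-U. Bux and K. Wortman. A geometric proof that $\mathrm{SL}_2(\mathbb Z[t,t^{-1}])$ is not finitely presented. *Algebr. Geom. Topol.*, 6:839–852, 2006.

[5] J. W. S. Cassels. *An Introduction to Diophantine Approximation*. Cambridge University Press, 1957.

[6] H. Chu. On the $GE_2$ of graded rings. *J. Algebra*, 90:208–216, 1984.

[7] P. M. Cohn. On the structure of the $GL_2$ of a ring. *Publ. Math. I.H.É.S.*, 30:5–53, 1966.

[8] F. Grunewald, J. Mennicke, and L. Vaserstein. On the groups $\mathrm{SL}_2(\mathbb Z[x])$ and $\mathrm{SL}_2(k[x,y])$. *Israel J. Math.*, 86:157–193, 1994.

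[9] M. Hazewinkel and C. F. Martin. A short elementary proof of Grothendieck's theorem on algebraic vectorbundles over the projective line. *J. Pure Appl. Algebra*, 25:207–211, 1982.

[10] K. P. Knudson. Homology and finiteness properties of $\mathrm{SL}_2(\mathbb Z[t,t^{-1}])$. *Algebr. Geom. Topol.*, 8:2253–2261, 2008.

[11] S. Krstić and J. McCool. The non-finite presentability of $IA(F_3)$ and $GL_2(\mathbb Z[t,t^{-1}])$. *Invent. Math.*, 129:595–606, 1997.

[12] T. Y. Lam. *Serre's Problem on Projective Modules*. Springer-Verlag, 2006.

[13] J. Milnor. *Introduction to Algebraic K-Theory*. Princeton University Press, 1971.

[14] A. A. Suslin. On the structure of the special linear group over polynomial rings. *Math. USSR Izv.*, 11:221–238, 1977.
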